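\documentclass[10pt]{article}
\usepackage[hmargin=0.9in,vmargin=0.8in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
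\newcommand{\fm}{\mathfrak m}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fG}{\mathfrak G}
\newcommand{\WW}{\mathbb W}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\hotimes}{\mathbin{\widehat\otimes}}

\title{The length of mod $p$ Hecke eigenspaces for $\GL_2(F)$\\ over unramified extensions $F/\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F/\Qp$ be unramified of degree $f\geq2$. Let $\pi$ be the representation of $\GL_2(F)$ cut out of the mod $p$ cohomology of Shimura curves by a Galois representation whose local component $\rhobar$ is reducible. Under the usual genericity and multiplicity one hypotheses, we prove that $\pi$ has length exactly $f+1$ and is semisimple when $\rhobar$ is, as predicted by Breuil and Pa\v sk\=unas. The proof uses the Igusa stack to construct an action of $W_F^{f+1}\rtimes S_{f+1}$ on a space of Whittaker vectors.
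\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\Qp$. The smooth irreducible mod $p$ representations of $\GL_2(\Qp)$ are completely known. When $F\neq\Qp$ there are far too many of them. Breuil and Pa\v sk\=unas built large families of supersingular representations from diagrams~\cite{BP12}, and irreducible representations need not even be admissible~\cite{Le19,GS20,GLS23,Hua26,LS26}. The representations relevant to the Langlands program are those found in the cohomology of Shimura curves, and a basic problem is to decompose them.

Suppose that $F$ is unramified of degree $f\geq2$. Let $E$ be a totally real field in which $p$ is inert, with place $v\mid p$ and $E_v=F$. Let $D$ be a quaternion algebra over $E$ that is split at $v$ and at exactly one infinite place. Fix a level $V^v$ away from $v$ and an absolutely irreducible representation $\rbar:\Gal(\overline E/E)\to\GL_2(\FF)$ over a sufficiently large finite field of characteristic $p$. Put $\rhobar=\rbar|_{\Gal(\overline F/F)}$ and
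\begin{equation}\label{eq:pi}
\pi=\varinjlim_{V_v}\Hom_{\Gal(\overline E/E)}\bigl(\rbar,H^1_{\text{\'et}}(\Sh_{V^vV_v,\overline E},\FF)\bigr).
\end{equation}
We assume $\pi\neq0$. Lengths are always computed over $\overline{\FF}_p$.

For $\rhobar$ reducible and generic, and in multiplicity one, Breuil and Pa\v sk\=unas predicted that $\pi$ consists of two principal series and $f-1$ supersingular representations, and is semisimple exactly when $\rhobar$ is (see~\cite[p.~107]{BP12} and~\cite[\S1.1]{BHHMS4}). This is known for $f=2$~\cite{HW22,BHHMS2}. For general $f$, Breuil, Herzig, Hu, Morra and Schraen proved that the length is at most $f+1$~\cite{BHHMS4}; see~\cite{Ber26,DLLM26} for further finiteness results. As noted in~\cite[\S1.1]{BHHMS4}, no example was known in which the supersingular part of $\pi$ is reducible.

Following~\cite[\S1.1]{BHHMS4}, we call $\rbar$ generic if the following hold. It is absolutely irreducible over $E(\mu_p)$. Its framed deformation ring is formally smooth at each place $w\nmid p$ where $D$ or $\rbar$ ramifies. In the reducible case, $\rhobar$ is on inertia, up to twist, an extension of $1$ by $\omega_f^{\sum(r_j+1)p^j}$ with $\max\{12,2f+1\}\leq r_j\leq p-\max\{15,2f+4\}$. Multiplicity one means that the $\GL_2(\cO_F)$-socle of $\pi$ is multiplicity free. We prove the prediction under these hypotheses.

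\begin{theorem}[Main theorem]\label{thm:main}
Assume that $\rbar$ is generic, that $\rhobar$ is reducible, and that $\pi$ has multiplicity one. Then $\pi$ has length exactly $f+1$.
\begin{enumerate}
\item If $\rhobar$ is split, then $\pi$ is the direct sum of two principal series and $f-1$ pairwise nonisomorphic irreducible supersingular representations.
\item If $\rhobar$ is nonsplit, then $\pi$ has a principal series as a subrepresentation and another as a quotient. Between them lies a uniserial representation with $f-1$ pairwise nonisomorphic supersingular constituents.
\end{enumerate}
\end{theorem}

What is new is the semisimplicity in (1) and the lower bound on the length. The bound needs neither genericity nor multiplicity one, and holds for every $p$.

\begin{theorem}\label{thm:lower}
Let $\pi$ be as in~\eqref{eq:pi}, or more generally as in Section~\ref{sec:cohomology}. Suppose that $\rhobar^{\mathrm{ss}}=\chi_1\oplus\chi_2$ with $\chi_1\neq\chi_2$, and that $\pi$ contains a principal series. Then $\pi$ has length at least $f+1$.
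\end{theorem}

The proof studies the restriction of $\pi$ to the mirabolic subgroup. A character of the unipotent radical with values in a perfectoid field determines a divisor of degree $f$ on the Fargues--Fontaine curve. The Shimura curve lives over one further point of that curve. In Section~\ref{sec:whittaker} we show that the Whittaker module of completed cohomology is symmetric in these $f+1$ points. The Galois action at the last point therefore produces Galois actions at the other $f$. Section~\ref{sec:realization} turns subrepresentations of $W_F^f\rtimes S_f$ into mirabolic subrepresentations of $\pi$, and separates them by an alternating sum of residues over the affine symmetric group. Section~\ref{sec:length} concludes: the constituents correspond to the $f+1$ orbits of $S_f$ on $\{\chi_1,\chi_2\}^f$.

\paragraph{Related work.}
The interplay between Hecke modifications and Whittaker coefficients on symmetric powers of a curve is due to Drinfeld and Laumon~\cite{Dri83,Lau87}. Its form on the Fargues--Fontaine curve goes back to Fargues~\cite{Far20}. The ring $A$ of Section~\ref{sec:realization}, and the local system $\rhobar^{\boxtimes f}$ on its spectrum, come from~\cite{BHHMS2,BHHMS3}. Passing to representations by polar parts follows Colmez~\cite{Col10}. For $f=2$, perfectoid methods are used in~\cite{BHH26} to attach a mirabolic representation to $\rhobar$. Our main geometric input is the Igusa stack of Daniels, van Hoften, Kim and Zhang~\cite{DvHKZ26}.

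\section{Notation and conventions}\label{sec:notation}

Put $q=p^f$ and $k=\overline{\FF}_p$. We assume $\FF_q\subset\FF\subset k$, write $|\FF|=p^h$, and let $\mathrm{Fr}$ be the $p^h$-th power map. Set
\[
G=\GL_2(F),\qquad P=\begin{pmatrix}F^\times&F\\0&1\end{pmatrix},\qquad d_c=\begin{pmatrix}c&0\\0&1\end{pmatrix}.
\]
Identify the unipotent radical $N$ of $P$ with $F$. For $n\geq0$ put $N_n=p^{-n}\cO_F$ and $\Lambda_n=k[[N_n]]$. Then $\Lambda_0=k[[Y_j:j\in\Z/f]]$, where $Y_j=\sum_{\lambda\in\FF_q^\times}\lambda^{-p^j}[\lambda]$ and $[\lambda]\in N_0$ is the Teichm\"uller lift. Multiplication by $p$ on $N_0$ sends $Y_j$ to $Y_{j-1}^p$.

\subsection{Cohomology}\label{sec:cohomology}

We allow $E$ to have other places above $p$. Fix a neat tame level $K^p$, and let $\Sh=\varprojlim_{K_p}\Sh_{K^pK_p}$. Let $\fm$ be the maximal ideal attached to $\rbar$ in the unramified Hecke algebra over $\FF$, and put
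\[
H=\varinjlim_{K_p}H^1_{\text{\'et}}(\Sh_{K^pK_p,\overline E},\FF)_\fm\otimes_\FF k.
\]
This is an admissible representation of $(D\otimes\Qp)^\times$. Since $\rbar$ is irreducible, $H^0$ and $H^2$ vanish after localizing at $\fm$, at every level. The Hochschild--Serre spectral sequence then gives $H^i(N_n,H)=0$ for $i>0$. Thus $H$ is an injective smooth $N_n$-representation.

Let $\fJ\supset\fm$ be any set of $\FF$-linear combinations of Hecke operators away from $v$; group elements at the other places above $p$ are allowed. By the Eichler--Shimura relation and~\cite{BLR91}, $H[\fm]$ is a direct sum of copies of $\rbar$. Hence
\[
H[\fJ]=\rbar\otimes_\FF\pi
\]
for an admissible representation $\pi$ of $G$ over $k$, defined over $\FF$. For $K^p$ normal in $V^v$ and $\fJ=\fm\cup\{g-1:g\in V^v\}$, this is the scalar extension of~\eqref{eq:pi}. A principal series contained in $\pi$ is understood to be defined over $\FF$, together with its embedding.

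\subsection{The Fargues--Fontaine curve}

We use the standard facts of~\cite{FF18,Far20} and~\cite[Chapter~II]{FS21}. Perfectoid spaces and their products are taken over $k$. The letter $S$ denotes an affinoid perfectoid space $\Spa(R,R^+)$, with pseudo-uniformizer $\varpi$. The sign $\approx$ denotes an almost isomorphism. Let $\cV_n(S)=B_S^{\phi^f=p^n}$ be the space of sections of $\cO(n)$ on the Fargues--Fontaine curve of $F$ over $S$. For $\psi\in\cV_f(S)$ put
\[
\chi_\psi(n)=\exp\Bigl(\sum_{i=0}^{f-1}p^{-i}\phi^i(n\psi)\Bigr)\in1+R^{\circ\circ}\qquad(n\in N),
\]
where $\exp$ is the inverse of $\log[\,\cdot\,]:1+R^{\circ\circ}\xrightarrow{\sim}B_S^{\phi=p}$. This identifies $\cV_f(S)$ with the group of continuous characters $N\to1+R^{\circ\circ}$. In particular the $Y_j$ are functions on $\cV_f$.

Let $C$ be the completed algebraic closure of $k((T))$, with $\val(T)=1$, and put $\cD=\Spa\,C$. Lubin--Tate theory identifies $C$ with the tilt of $\widehat{\overline F}$, and makes $\cD\to\mathrm{Div}^1$ a torsor under the Weil group $W_F$. A point $x\in\cD(S)$ gives the section
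\[
t_x=\sum_{n\in\Z}\bigl[T(x)^{q^{-n}}\bigr]p^n\in\cV_1(S),
\]
whose divisor is the image of $x$. The group $W_F$ scales $t_x$ through the reciprocity map $W_F\to F^\times$. For geometric points, we write $x\sim y$ if their divisors agree. Equivalently, $T(x)$ lies in the Lubin--Tate orbit $F^\times\cdot T(y)$. This forces $\val\,T(x)\in q^\Z\,\val\,T(y)$.

Let $\cU_n\subset\cD^n$ be the open subspace where $x_i\not\sim x_j$ for $i\neq j$. Put $\fG_n=W_F^n\rtimes S_n$, and let $\nu:\fG_n\to F^\times$ be the product of the reciprocity maps. The map $x\mapsto t_{x_1}\cdots t_{x_n}$ is equivariant through $\nu$. For $n=f$ it makes $\cU_f$ a $\ker\nu$-torsor over the locus $U\subset\cV_f$ of nonzero sections with simple zeros.

\begin{lemma}\label{lem:connected}
Let $C'$ be an algebraically closed perfectoid field. The complement in $\cD^n\times\Spa\,C'$ of finitely many loci $x_i\sim x_j$ $(i\neq j)$ and $x_i\sim y$ $(y\in\cD(C'))$ is nonempty and connected.
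\end{lemma}

\begin{proof}
Suppose $n=1$. The space $\cD\times\Spa\,C'$ is the limit, over finite separable extensions $k((u))/k((T))$, of perfected punctured open discs with coordinate $u$. At level $T$, the removed set meets each closed annulus in a compact set of $C'$-points. Its complement is thus an increasing union of closed annuli with finitely many small open discs removed. By Weierstrass preparation, the preimage of such a set at level $u$ has the same shape. It is connected, and so is the limit.

In general, realize two given points over a common field. Choose a third point whose coordinates have valuations distinct modulo $q^\Z$ from each other and from all those already present. Each given point is joined to the third by changing one coordinate at a time, and each step stays in a connected curve as above.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\mathbf B$ be a $C$-Banach space of countable type, with a bijective $\mathrm{Fr}$-semilinear map $\varphi$ such that $\|\varphi b\|=\|b\|^{p^h}$. Then $\mathbf B^{\varphi=1}\otimes_\FF C\to\mathbf B$ is injective, and for $S$ over $C$,
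\[
(\mathbf B\hotimes_CR)^{\varphi\otimes\mathrm{Fr}=1}=\mathbf B^{\varphi=1}\otimes_\FF R^{\mathrm{Fr}=1}.
\]
\end{lemma}

\begin{proof}
Injectivity follows by applying $\varphi$ to a shortest linear relation. Let $\xi$ be an invariant tensor, and let $s_i$ be its distance from the set of tensors of rank at most $i$. The map $\varphi\otimes\mathrm{Fr}$ is bijective and preserves rank, so $s_i=s_i^{p^h}$. Since $s_i\to0$, some $s_i$ vanishes. Tensors of rank at most $i$ form a closed set, as one sees by expanding in a Schauder basis of $\mathbf B$. Hence $\xi\in\mathbf B_0\otimes R$ for a smallest finite-dimensional subspace $\mathbf B_0$. This subspace is $\varphi$-stable, so it has a $\varphi$-fixed basis by Lang's theorem.
\end{proof}

\section{Whittaker modules and compatible actions}\label{sec:whittaker}

\subsection{The Whittaker sheaf}

Put $M=\Hom_N(C_c^\infty(N,k),H)$, with $P$ acting by conjugation. For each $n$ we have $M=\Hom_{N_n}(C^\infty(N_n,k),H)$. Since $H$ is injective over $N_n$, the module $M$ is the completion of a free $\Lambda_n$-module of countable rank, and $H=M\otimes_{\Lambda_n}C^\infty(N_n,k)$.

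For $\psi\in\cV_f(S)$, let $N$ act on $R^+$ through $\chi_\psi$. Let $\cL^+(S,\psi)$ be the $\varpi$-adic completion of $M\otimes_{k[N]}R^+$, and put $\cL(S,\psi)=\cL^+(S,\psi)[1/\varpi]$. Evaluating at the generator of the $\chi_\psi$-eigenspace in $C^\infty(N_n,R^+/\varpi^a)$ gives
\begin{equation}\label{eq:whittaker}
\cL^+(S,\psi)/\varpi^a=\varinjlim_nM\otimes_{\Lambda_n}R^+/\varpi^a=\varinjlim_nH^0\bigl(N_n,H\otimes_k(R^+/\varpi^a)\otimes\chi_\psi^{-1}\bigr).
\end{equation}
The transition maps on the right are corestrictions. The middle term is a filtered colimit of free modules. Hence $\cL$ is a v-sheaf of Banach modules on $\cV_f$, with norm defined by $\cL^+$.

The element $d_c$ gives an isomorphism $\cL(S,c\psi)\to\cL(S,\psi)$, so $\cL$ is $F^\times$-equivariant. Applying $\mathrm{Fr}$ to the coefficients maps $\cL(S,\psi)$ to $\cL(S,p^h\psi)$. Composing with $d_p^h$, we get a semilinear bijection $\varphi$ of $\cL(S,\psi)$, which raises norms to the power $p^h$. The Hecke operators away from $v$ and the group $\Gal(\overline E/E)$ act on $\cL$ and commute with all this structure.

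\subsection{A vanishing lemma}

The following lemma will remove the contribution of the fibre of the Hodge--Tate period map over $\infty$.

\begin{lemma}\label{lem:vanishing}
Let $\mathcal Y$ be a spatial diamond over $C$ with an action of $\cV_1$. Let $S$ lie over $C$, let $t\in\cV_1(S)$ and $\psi\in\cV_f(S)$, and suppose that $t$ divides $\psi$ at no geometric point of $S$. Let $n\in N$ act on $\mathcal Y_S$ by $nt$. Then, for all $i,j,a$,
\[
\varinjlim_nH^j\bigl(N_n,H^i(\mathcal Y_S,\cO^+/\varpi^a)\otimes\chi_\psi^{-1}\bigr)\approx0.
\]
\end{lemma}

\begin{proof}
Take $\varpi\in C$ and put $Q=\fm_C\otimes H^i(\mathcal Y,\cO^+/\varpi^a)$. For every $\Spa(R',R'^+)$ over $C$, the ring $R'^+$ is flat over $\cO_C$. Computing on an affinoid perfectoid hypercover gives $H^i(\mathcal Y_{R'},\cO^+/\varpi^a)\approx Q\otimes_{\cO_C}R'^+$.

The group $\cV_1=\mathrm{Spf}\,k[[u^{1/p^\infty}]]$ is the universal cover of the Lubin--Tate group $\mathbb G$ over $k$. Restricting the action to the disc $\mathbb D_\delta=\{|u|\leq|\varpi|^\delta\}$ gives a map $Q\to Q\otimes\cO^+(\mathbb D_\delta)$. Modulo $u^b$, the elements of $\cO^+(\mathbb D_\delta)$ have coefficients in $\varpi^{-\delta b}\cO_C$. Since $Q=\fm_C\otimes Q$, letting $\delta\to0$ gives compatible maps
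\[
Q\longrightarrow Q\otimes_kk[u^{1/p^\infty}]/(u^b).
\]
They make $Q$ a comodule for the formal group $\cV_1$, and recover the action of $\cV_1(S)$ on $Q\otimes R^+$.

The Cartier dual $\mathbb G^\vee$ is connected of dimension $f-1$. Its universal cover is $\cV_{f-1}=\mathrm{Spf}\,k[[z_1^{1/p^\infty},\dots,z_{f-1}^{1/p^\infty}]]$, with Weil pairing $\langle t,\psi'\rangle=\chi_{t\psi'}(1)$ up to sign; see~\cite{SW13}. Apply Cartier duality to the subgroups $p^{-n}T_p\mathbb G$ of $\cV_1$. We find that $Q\otimes R^+$ is a module over $\mathcal S=R^+[[z^{1/p^\infty}]]$, that each element is killed by a power of $(z)$, and that $n\in N$ acts by the function $\langle nt,\cdot\rangle$. The colimit in the statement is therefore a $(z)$-power torsion $\mathcal S/\varpi^a$-module, killed by all the functions
\[
g_n=\langle nt,\cdot\rangle-\chi_\psi(n)\qquad(n\in N).
\]

Let $n_1,\dots,n_f$ be a $\Z_p$-basis of $N_0$. A common zero $\psi'$ of the $g_{n_i}$ would satisfy $\psi=\pm t\psi'$, so there is none. On the closed polydisc $|z_i|\leq|\varpi|^\delta$ over $S$ we can thus write $\varpi^c=\sum_ih_ig_{n_i}$ with $h_i\in\cO^+$. Taking $p^m$-th roots gives
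\[
\varpi^{c/p^m}=\sum_ih_i^{1/p^m}g_{n_i/p^m}.
\]
Modulo $(z)^b$, the coefficients of $h_i^{1/p^m}$ lie in $\varpi^{-\delta(b+f)}R^+$. Given $b$ and $\epsilon>0$, choose $\delta$ small and then $m$ large. It follows that $\varpi^\epsilon$ lies in the ideal generated by the $g_n$, $(z)^b$ and $\varpi^a$. This proves the lemma.
\end{proof}

\subsection{The Igusa stack}

We use the following result of~\cite[\S1.2]{DvHKZ26}, whose precise compatibilities are those of~\cite[Definition~5.4]{Kim25}. Let $\mathbf G$ be the group over $\Qp$ defined by $D^\times$. There is a v-stack $\Igs$ over $\Bun_{\mathbf G}$ and an isomorphism
\begin{equation}\label{eq:igusa}
\Sh_F^\diamond\cong\Igs\times_{\Bun_{\mathbf G}}\mathbb P^{1,\diamond}_F,
\end{equation}
whose second projection is the Hodge--Tate period map. It is compatible with the Hecke action away from $p$. The group $\mathbf G(\Qp)$ and the absolute Frobenius act on $\Sh_F^\diamond$ through the second factor.

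Here $\mathbb P^1$ parametrizes modifications of the trivial bundle at $v$; the torsors at the other places above $p$ remain trivial. Over $y\in\cD(S)$, the point $z$ corresponds to
\[
\mathcal E_z=\{(a,b)\in\cO^2:a(y)=z\,b(y)\}.
\]
With the opposite sign convention one dualizes the bundles. This composes the action of $G$ with an automorphism, which does not affect our theorems.

\begin{proposition}\label{prop:exchange}
For $S$ admitting a map to $\cD$ and $s\in\cV_{f+1}(S)$, there is an $R$-module $\cA(S,s)$, functorial in $S$. It carries an $F^\times$-equivariant structure, a semilinear map $\varphi$, and Hecke operators away from $v$. Every factorization $s=\psi t_y$, with $y\in\cD(S)$, gives a map
\[
a_y:\cA(S,s)\longrightarrow\cL(S,\psi)
\]
compatible with these structures, with the following properties.
\begin{enumerate}
\item If $\psi$ and $t_y$ have no common zero, then $a_y$ is an isomorphism. In that case $a_xa_y^{-1}$ does not increase norms, for any other factorization $s=\psi't_x$.
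\item For $w\in W_F$ and fixed $\psi$, the maps $a_y$ and $a_{wy}$ differ, through the $F^\times$-equivariance of $\cA$, by the Galois action of $w$ on $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the v-sheaf of extensions $0\to\cO(-1)\to\mathcal E\to\cO\to0$, and put $\mathcal Z=\Igs\times_{\Bun_{\mathbf G}}\mathcal B$. Push the universal extension out along $s:\cO(-1)\to\cO(f)$. The splittings of the result form a $\cV_f$-torsor on $\mathcal B_S$. Through the character $\psi\mapsto\chi_\psi(1)$, this torsor defines an invertible $\cO^+$-module $L_s$. Put
\[
\cA_a(S,s)=\varinjlim_{\Omega}H^1\bigl(\mathcal Z_S,j_{\Omega!}L_s/\varpi^a\bigr)_\fm,\qquad\cA(S,s)=\bigl(\varprojlim_a\cA_a(S,s)\bigr)[1/\varpi],
\]
where $j_\Omega:\Omega\hookrightarrow\mathcal Z_S$ runs over the quasicompact open subspaces. Rescaling the subbundle $\cO(-1)$ by $c\in F^\times$ identifies $L_{cs}$ with $L_s$. This gives the equivariance, and $\varphi$ is defined as for $\cL$. No point of $\cD$ enters this construction.

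Now let $s=\psi t_y$, and let $\Sh_S$ be the base change of $\Sh$ along $y$. For $z\neq\infty$, the bundle $\mathcal E_z$ is an extension of $\cO$ by $\cO(-y)$, and $t_y$ identifies $\cO(-y)$ with $\cO(-1)$. The resulting map $\mathbb A^1_S\to\mathcal B_S$ is the boundary map of
\[
0\longrightarrow\cO(-1)\xrightarrow{\ t_y\ }\cO\longrightarrow\cO_y\longrightarrow0.
\]
It is the $N$-torsor of splittings of the pushout along $t_y$. Let $j:\Sh_S^\circ\hookrightarrow\Sh_S$ be the preimage of $\mathbb A^1$. By~\eqref{eq:igusa} we have $\mathcal Z_S=\Sh_S^\circ/N$, and $L_s$ is associated with the character $\chi_\psi$. We fix the sign in the definition of $L_s$ so that its sections are the $\chi_\psi$-eigenfunctions on $\Sh_S^\circ$.

Let $\Omega_n\subset\Sh_S^\circ$ be the preimage of the disc $|z|\leq|p|^{-n}$. The translates of a slightly larger disc under $N/N_n$ are disjoint. Hence the $\Omega_n/N_n$ are quasicompact opens exhausting $\mathcal Z_S$, and the cohomology of the extension by zero from $\Omega_n/N_n$ can be computed on $\Sh_S/N_n$. The transition maps become corestrictions. As $\Sh_S$ is spatial, cohomology commutes with filtered colimits of sheaves, and we obtain
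\[
\cA_a(S,s)=\varinjlim_nH^1\bigl(N_n,R\Gamma(\Sh_S,j_!\cO^+/\varpi^a)\otimes\chi_\psi^{-1}\bigr)_\fm.
\]
The primitive comparison theorem~\cite[Theorem~5.1]{Sch13}, followed by flat base change to $S$, gives
\[
R\Gamma(\Sh_S,\cO^+/\varpi^a)_\fm\approx H\otimes_kR^+/\varpi^a\,[-1].
\]
By~\eqref{eq:whittaker}, the map $j_!\cO^+\to\cO^+$ now induces an almost morphism $\cA_a(S,s)\to\cL^+(S,\psi)/\varpi^a$. These morphisms define $a_y$.

The cone of $j_!\cO^+\to\cO^+$ is supported on the fibre over $\infty$. Since $\mathcal E_\infty=\cO\oplus\cO(-y)$, this fibre is $\mathcal Y_S$, where $\mathcal Y$ is the fibre of $\Igs$ over the bundle $\cO\oplus\cO(-1)$ on the curve over $C$, and $S$ lies over $C$ through $y$. The diamond $\mathcal Y$ is spatial, being the fibre of the period map over a point. The group $\cV_1=\Hom(\cO(-1),\cO)$ acts on it by unipotent automorphisms, and $n\in N$ acts on $\mathcal Y_S$ as $nt_y$. If $\psi$ and $t_y$ have no common zero, Lemma~\ref{lem:vanishing} shows that $\cA_a(S,s)\approx\cL^+(S,\psi)/\varpi^a$. This proves (1).

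The element $d_c$ maps $\mathcal E_z$ to $\mathcal E_{cz}$ and acts by $c$ on the subbundle. So $a_y$ is $F^\times$-equivariant, and hence commutes with $\varphi$. Finally, replacing $y$ by $wy$ changes neither the divisor nor the modifications $\mathcal E_z$. It rescales $t_y$, and it changes the identification of the cohomology of $\Sh_S$ with $H$ by $w$. For $w$ outside inertia, this last point is the compatibility of~\eqref{eq:igusa} with Frobenius. This proves (2).
\end{proof}

\subsection{The action of \texorpdfstring{$\fG_{f+1}$}{G(f+1)}}

Pull $\cL$ back to $\cD^f$ along the product map. Fix $y=(y_1,\dots,y_f)\in\cU_f(C)$, and let $\mathbf B_y$ be the fibre of $\cL$ at $y$. It satisfies the hypotheses of Lemma~\ref{lem:rigid}. Let $S$ lie over $C$, and let $x\in\cD^f(S)$ satisfy $x_i\not\sim y_j$ everywhere, for all $i,j$. Put
\[
\psi_i=t_{y_1}\cdots t_{y_i}\,t_{x_{i+1}}\cdots t_{x_f},\qquad\text{so that}\qquad\psi_{i-1}t_{y_i}=\psi_it_{x_i}.
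\]
The sections $\psi_{i-1}$ and $t_{y_i}$ have no common zero. Composing the maps $a_{x_i}a_{y_i}^{-1}$ gives
\begin{equation}\label{eq:theta}
\Theta_y:\cL(S,x)\longrightarrow\mathbf B_y\hotimes_CR.
\end{equation}
This map is functorial in $S$, commutes with $\varphi$, and does not increase norms. It is an isomorphism when $x\in\cU_f(S)$. It will matter that $\Theta_y$ is also defined where two of the $x_i$ meet.

\begin{proposition}\label{prop:action}
The sheaf $\cL^{\varphi=1}$ is constant on $\cU_f$. Let $\WW$ be its $\FF$-vector space of global sections. The natural action of $\fG_f$ on $\WW$ extends to an action of $\fG_{f+1}$ that commutes with the Hecke operators away from $v$. The last factor $W_F$ acts through the Galois action on $H$.
\end{proposition}

\begin{proof}
The domains of the isomorphisms $\Theta_y$ cover $\cU_f\times\Spa\,C$. By Lemma~\ref{lem:rigid}, $\cL^{\varphi=1}$ is constant on each of them. By Lemma~\ref{lem:connected}, their finite intersections are nonempty and connected. Hence $\cL^{\varphi=1}$ is constant on $\cU_f\times\Spa\,C$. Its descent datum to $\cU_f$ lives on $\cU_f\times\Spa\,C\times\Spa\,C$, which is connected by the same lemma. The datum is thus a single automorphism $g$, and the cocycle condition reads $g^2=g$. So $\cL^{\varphi=1}$ is constant on $\cU_f$.

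Pull $\cA$ back to $\cU_{f+1}$ along the product map. This pullback is $\fG_{f+1}$-equivariant. Proposition~\ref{prop:exchange}, applied with the last point, identifies it with the pullback of $\cL$ along $\cU_{f+1}\to\cU_f$. Since $\cU_{f+1}$ is connected, $\Gamma(\cU_{f+1},\cA^{\varphi=1})=\WW$. The assertions now follow from the compatibilities in that proposition.
\end{proof}

\section{From local systems to smooth representations}\label{sec:realization}

\subsection{Polar parts}

Let $A$ be the ring of series $\sum_{I\in\Z^f}c_IY^I$ over $k$ with only finitely many terms below each total degree. Let $A_j\subset A$ be the subring where $I_j\geq0$. The affinoid perfectoid open subspace
\[
U_0=\{|Y_0|=\dots=|Y_{f-1}|\neq0\}\subset\cV_f
\]
is stable under $F^\times$, and $\cO(U_0)$ is the completed perfection of $A$. It is contained in $U$; see~\cite[\S2.4]{BHHMS3}.

\begin{lemma}\label{lem:beta}
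We have $\cL(U_0)=M\hotimes_{\Lambda_0}A$. There is an $N$-equivariant map $\beta:\cL(U_0)\to H$ with
\[
\ker\beta=\sum_jM\hotimes_{\Lambda_0}A_j.
\]
It commutes with the Hecke and Galois operators, and with each $d_c$ up to a scalar.
\end{lemma}

\begin{proof}
The ring $\cO(U_0)$ is the completed union of the rings $A^{(n)}=\Lambda_n\otimes_{\Lambda_0}A$. The monomials $Y^I$ with $I\in([0,1)\cap p^{-n}\Z)^f$ form an orthogonal $A$-basis of $A^{(n)}$, with norms between $|Y_0|^f$ and $1$. Hence $M\hotimes_{\Lambda_0}A\to M\hotimes_{\Lambda_n}A^{(n)}$ is an isomorphism, and it changes norms by a factor bounded independently of $n$. This gives the first assertion.

The quotient $\overline A=A/\sum_jA_j$ is spanned by the monomials with all exponents negative. It is the injective hull of $k$ over $\Lambda_0$, hence isomorphic to $C^\infty(N_0,k)$. Multiplication by $c\in\cO_F\setminus\{0\}$ on $N_0$ induces an endomorphism of $A$ permuting the $A_j$, and so acts semilinearly on $\overline A$. This action and that of $d_c$ on $C^\infty(N_0,k)$ both have bijective linearizations. They therefore differ by a cocycle $(u_c)$ with values in $\Lambda_0^\times$. After multiplying the isomorphism by a convergent infinite product, we may assume that $u_p$ is constant. The cocycle relation then shows that each $u_c$ is fixed by the endomorphism induced by $p$, so it is constant too.

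Define $\beta(m\otimes a)=m(\overline a)$, where $\overline a\in C^\infty(N_0,k)$ is the class of $a$. The equivariance is now clear. The kernel is computed in a topological $\Lambda_0$-basis of $M$.
\end{proof}

Call a subspace $V\subset\WW$ \emph{finite} if it is finite-dimensional and $\fG_f$-stable, and $\fG_f$ acts on it through a finite discrete quotient. Descending along $\cU_f\to U$, a finite subspace defines an $F^\times$-equivariant \'etale local system $\underline V\subset\cL^{\varphi=1}$ on $U$. Put
\[
\mathbf D(V)=\Gamma(U_0,\underline V\otimes_\FF\cO),\qquad\Pi(V)=\beta(\mathbf D(V))\subset H.
\]
The functor $\mathbf D$ is exact, and $\mathbf D(V)$ is a finite projective $\cO(U_0)$-module. By Lemma~\ref{lem:beta}, $\Pi(V)$ is a $P$-subrepresentation on which $Y_0$ acts surjectively, and $\Pi(V+V')=\Pi(V)+\Pi(V')$. The aim of this section is the following statement.

\begin{proposition}\label{prop:strict}
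If $V'\subsetneq V$ are finite subspaces of $\WW$, then $\Pi(V')\subsetneq\Pi(V)$.
\end{proposition}

\subsection{Sheets and edges}

We work in $\cD^f\times\Spa\,C$, with valuations normalized by the last factor, and write $r_i=\val\,T(x_i)$. Let $\mathbf W$ be the set of $w\in\Z^f$ whose entries are distinct modulo $f$ and have sum $f(f-1)/2$. Put $w^0=(0,1,\dots,f-1)$, and let $\sgn(w)$ be the sign of the permutation of residues defined by $w$. The \emph{sheet} $\mathsf S_w$ is the polycircle $r_i=p^{w_i}$.

For $j\in\Z/f$, let $a,b$ be the indices with $w_a\equiv j$ and $w_b\equiv j+1$. Let $s_jw$ be obtained by raising $w_a$ and lowering $w_b$ by one. Then $s_j$ is an involution of $\mathbf W$ that reverses $\sgn$. The \emph{edge} $\mathsf E_{w,j}$ is the polyannulus
\[
r_a=p^{w_a}\alpha,\qquad r_b=p^{w_b-1}(p+1-\alpha),\qquad1\leq\alpha\leq p,\qquad r_i=p^{w_i}\quad(i\neq a,b).
\]
Its two ends are $\mathsf S_w$ and $\mathsf S_{s_jw}$. Put $\gamma=(q-1)/(p-1)$.

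\begin{lemma}\label{lem:newton}
Evaluate the functions $Y_n$ at $\psi=t_{x_1}\cdots t_{x_f}$.
\begin{enumerate}
\item On each sheet, $\val\,Y_n=\gamma$ for all $n$.
\item On $\mathsf E_{w,j}$, we have $\val\,Y_n=\gamma$ for $n\not\equiv-j-1$, and $\val\,Y_{-j-1}\geq\gamma$.
\item On $\mathsf S_{w^0}$, we have $\prod_nY_n=\pm(1+\epsilon)\prod_iT(x_i)^{\gamma/p^{w_i^0}}$ with $|\epsilon|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to work at rank one geometric points. Write $\psi=\sum_{n\in\Z}[c_n]p^n$, where $b_n=c_n^{p^n}$ depends only on $n$ modulo $f$~\cite[\S4.2]{FF18}. Let $\mathrm{AH}$ be the Artin--Hasse exponential, so that $\log[\mathrm{AH}(b)]=\sum_n[b^{p^{-n}}]p^n$. The definition of $\chi_\psi$ gives $\chi_\psi([\lambda])=\prod_{n\bmod f}\mathrm{AH}(\lambda^{p^n}b_n)$. Hence $Y_n=-b_n$ modulo terms of degree at least two in the $b_m$. It is enough to prove the assertions for the $b_n$.

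Gauss valuations are multiplicative. So the Newton polygon of $\psi$ has height at $n$ equal to the minimum of $\sum_ir_iq^{-n_i}$ over tuples with $\sum_in_i=n$. List the numbers $r_iq^m$ in increasing order as $(\rho_e)_{e\in\Z}$, indexed so that $\rho_e=p^e$ on the sheets. The minimum is then
\[
\rho_{-n}+\rho_{1-n}+\dots+\rho_{f-1-n},
\]
and it is a lower bound for $\val\,c_n$. If $\rho_{-n-1}<\rho_{-n}$, then $n$ is a vertex and the minimizing tuple is unique. In that case $c_n$ equals $\prod_iT(x_i)^{q^{-n_i}}$ up to a $1$-unit.

On a sheet every $n$ is a vertex and the sum is $p^{-n}\gamma$, which proves (1). As $n$ runs over $\Z/f$, the number $p^nr_iq^{-n_i}$ runs over $1,p,\dots,p^{f-1}$. This proves (3).

On $\mathsf E_{w,j}$, each pair $(p^e,p^{e+1})$ with $e\equiv j$ is replaced by a pair $(p^e(1+\delta),p^e(p-\delta))$ with the same sum, where $0\leq\delta\leq(p-1)/2$. The other $\rho_e$ are unchanged. If $-n\not\equiv j+1$, the displayed sum splits no pair, so it is unchanged and $n$ is still a vertex. If $-n=e+1$ with $e\equiv j$, the sum increases by $\delta(p^{e+f}-p^e)\geq0$. This proves (2).
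\end{proof}

The map $\Theta_y$ is not defined where $x_i\sim y_j$. The next lemma shows that these singularities are removable.

\begin{lemma}\label{lem:removable}
Let $k((u))/k((T))$ be finite separable, and let $C'$ be an algebraically closed perfectoid field. Let $\mathsf A$ be a perfected closed annulus over $C'$ in $0<|u|<1$. Let $\Sigma\subset\mathsf A$ be the set of points where $T(u)$ lies in one of finitely many given Lubin--Tate orbits. Suppose that $\Sigma$ does not meet the boundary circles. Then every bounded analytic function $g$ on $\mathsf A\setminus\Sigma$ extends to $\mathsf A$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is the preimage of finitely many $\cO_F^\times$-orbits. On the orbit of a point $b$ we have $|[c]b-[c']b|=|b|^{q^m}$, where $m$ is the $p$-adic valuation of $c-c'$. Hence $\prod_{c\in(\cO_F/p^n)^\times}(T-[c]b)$ has absolute value at most $|b|^{(n-1)(q-1)q^{n-1}}$ on the orbit. Multiply over the orbits and apply Weierstrass preparation. We get monic polynomials $P_n(u)$ with roots in $\Sigma$ such that
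\[
\kappa_n=\sup_\Sigma|P_n|^{1/\deg P_n}\longrightarrow0.
\]

The Mittag-Leffler decomposition is isometric and commutes with Frobenius, so it holds for perfected affinoids. Apply it outside smaller and smaller discs covering $\Sigma$. We get $g=g_0+g_1$, where $g_0\in\cO(\mathsf A)$, and $g_1$ is a bounded analytic function on the perfected $\mathbb P^1\setminus\Sigma$ with $g_1(\infty)=0$.

Fix a point $u_0\notin\Sigma$, at distance $\delta$ from $\Sigma$, a large radius $\varrho$, and a rational number $\eta>0$. Apply the maximum principle to $|g_1|\,|P_n|^{\eta/\deg P_n}$ on the disc $|u|\leq\varrho$ with sufficiently small discs around $\Sigma$ removed. It gives
\[
|g_1(u_0)|\,\delta^\eta\leq\max\bigl\{\|g_1\|\,\kappa_n^\eta,\ \|g_1\|_{|u|=\varrho}\,\varrho^\eta\bigr\}.
\]
Letting $n\to\infty$, then $\eta\to0$, and then $\varrho\to\infty$, we find $g_1(u_0)=0$.
\end{proof}

\subsection{The residue functional}

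\begin{proof}[Proof of Proposition~\ref{prop:strict}]
We construct a linear form $\lambda$ on $\cL(U_0)$ that kills $\ker\beta$ and $\mathbf D(V')$ but not $\mathbf D(V)$.

Choose $y\in\cU_f(C)$ such that the $\val\,T(y_j)$ are distinct rational numbers in the open interval $(1,(p+1)/2)$. Every sheet lies in the domain where $\Theta_y$ is an isomorphism. This domain is connected, so by Lemma~\ref{lem:rigid} the map $\Theta_y$ carries the constant sheaf $\WW$ on it to a fixed subspace of $\mathbf B_y^{\varphi=1}$. Thus $V\otimes_\FF C$ embeds in $\mathbf B_y$, in the same way on every sheet. Since $\mathbf B_y$ has countable type, there is a bounded linear form $\ell$ on it that kills $V'$ but not $V$. Choose $\xi_0\in\mathbf D(V)$ such that $\ell\Theta_y(\xi_0)$ is nonzero on $\mathsf S_{w^0}$.

Let $k((u))/k((T))$ be finite separable of degree $e$, with completed perfection $K$, and let $\tau:C\to K$ be a $K$-linear map of norm at most one. Applying $\tau$ in each of the $f$ variables sends functions on an affinoid pulled back from $(\Spa\,K)^f\times\Spa\,C$ to functions at level $K$. This operation is functorial, is linear over the functions at level $K$, and does not increase sup norms. Functions of finite level are dense, and $C$ admits projections onto $K$ of norm arbitrarily close to one. So we can choose $K$ and $\tau$ such that the image of $\ell\Theta_y(\xi_0)$ on $\mathsf S_{w^0}$ is nonzero.

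For $\xi\in\cL(U_0)$, let $g_w(\xi)$ be the function $\tau\ell\Theta_y(\xi)$ on $\mathsf S_w$. It is a Laurent series in $u_1,\dots,u_f$ with exponents in $\Z[1/p]$. By Lemma~\ref{lem:newton}(1), its sup norm is bounded independently of $w$. For $I\in\Z[1/p]^f$ with positive entries, let $c_w(\xi)$ be its coefficient of $u^{-I}$, and put
\[
\lambda(\xi)=\sum_{w\in\mathbf W}\sgn(w)\,c_w(\xi)\in C.
\]
On $\mathsf S_w$ we have $\val(u^I)=\sum_iI_ip^{w_i}/e$, which tends to infinity with $w$. So the sum converges. By the choice of $\ell$, the form $\lambda$ kills $\mathbf D(V')$.

\emph{The form $\lambda$ kills $\ker\beta$.} Let $\xi\in M\hotimes A_{-j-1}$. By Lemma~\ref{lem:newton}(2), $\xi$ defines a bounded section of $\cL$ on each edge $\mathsf E_{w,j}$. Hence $g=\tau\ell\Theta_y(\xi)$ is a bounded analytic function on the edge away from the loci $x_i\sim y_m$. Cut the edge at $\alpha=(p+1)/2$. By the choice of $y$, these loci involve only $x_a$ on the first half and only $x_b$ on the second half, and they avoid the ends of both halves.

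The monomial $\mu=u_a^{p^{-w_a}}u_b^{p^{1-w_b}}$ has constant valuation on the edge. Fix a geometric point of the polycircle with coordinates $\mu$ and $u_i$ for $i\neq a,b$. The fibre of the first half over this point is a perfected annulus with coordinate $u_a$, and $g$ extends over it by Lemma~\ref{lem:removable}. The Laurent expansions of $g$ at the two ends of the first half therefore agree at every such point, so they are equal. The same holds for the second half, with coordinate $u_b$. Thus $c_w(\xi)=c_{s_jw}(\xi)$ for every $w$, and the terms of $\lambda(\xi)$ cancel in pairs. Lemma~\ref{lem:beta} now gives $\lambda(\ker\beta)=0$.

\emph{For a suitable $I$, the form $\lambda$ does not kill $\mathbf D(V)$.} Let $u^{-I_0}$ be a monomial whose term in $g_{w^0}(\xi_0)$ has maximal norm. Put $J_i=e\gamma/p^{w_i^0}$, and for large $n$ take
\[
\xi=(Y_0\cdots Y_{f-1})^{-n}\xi_0\in\mathbf D(V),\qquad I=I_0+nJ.
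\]
Write $\val_w$ for the valuation on $\mathsf S_w$. By Lemma~\ref{lem:newton}(1) and (3), there are constants $\kappa,\kappa'$, independent of $n$ and $w$, such that
\[
\val\,c_{w^0}(\xi)=\val_{w^0}(u^I)-nf\gamma+\kappa,\qquad\val\,c_w(\xi)\geq\val_w(u^I)-nf\gamma+\kappa'.
\]
Moreover $\val_w(u^I)=\sum_i(n\gamma+\kappa_i)p^{w_i-w_i^0}$, with constants $\kappa_i$. The integers $w_i-w_i^0$ have sum zero. By strict convexity, there is $\eta>0$ such that $\sum_ip^{w_i-w_i^0}\geq f+\eta$ for all $w\neq w^0$. For large $n$, the term indexed by $w^0$ is therefore strictly larger in absolute value than all the others. Hence $\lambda(\xi)\neq0$.

If $\Pi(V)=\Pi(V')$, then $\mathbf D(V)\subset\mathbf D(V')+\ker\beta$, which is impossible.
\end{proof}

\section{Length and semisimplicity}\label{sec:length}

We now assume the hypotheses of Theorem~\ref{thm:lower}. Choose $\varepsilon\in\FF[\Gal(\overline E/E)]$ acting on $\rbar$ as an idempotent of rank one, and identify $\pi$ with $\varepsilon H[\fJ]$. Put $\WW_\pi=\varepsilon\WW[\fJ]$.

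\begin{lemma}\label{lem:characters}
The space $\WW_\pi$ is a union of finite subspaces, and $\Pi(V)\subset\pi$ for each of them. Every character $\chi_{a_1}\boxtimes\dots\boxtimes\chi_{a_f}$ of $W_F^f$, with $a_i\in\{1,2\}$, is a subquotient of $\WW_\pi$. If $\rhobar$ is split, then $\WW_\pi$ is a direct sum of these characters.
\end{lemma}

\begin{proof}
By admissibility, finitely many elements of $\fm$ cut out $H[\fm]$. The last term of~\eqref{eq:whittaker} is left exact in $H$. It follows that the annihilator of $\rbar$ in $\FF[\Gal(\overline E/E)]$, which kills $H[\fm]$, also kills $\WW[\fJ]$. Hence
\[
\WW[\fJ]\cong\WW_\pi\boxtimes\rhobar\qquad\text{as a representation of }\fG_f\times W_F.
\]
By Proposition~\ref{prop:action}, $\WW[\fJ]$ is stable under $\fG_{f+1}$. Conjugating by $S_{f+1}$, we see that under each of the $f+1$ factors $W_F$ it is a direct sum of copies of $\rhobar$. This gives the finiteness and the last assertion. If $V\subset\WW_\pi$, then $\mathbf D(V)$ is killed by $\fJ$ and fixed by $\varepsilon$, so $\Pi(V)\subset\pi$.

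Next we show that $\WW[\fJ]\neq0$. The functions supported on the open Bruhat cell in a principal series contained in $\pi$ give an injective map $m_0:C_c^\infty(N,k)\to H[\fJ]$. It is an element of $M$ defined over $\FF$, and $d_p^hm_0=cm_0$ for some $c\in\FF^\times$. Since $C^\infty(N_n,k)$ is injective, $m_0$ belongs to a topological $\Lambda_n$-basis of $M$ for every $n$. By~\eqref{eq:whittaker}, its image in each fibre of $\cL$ is nonzero. Choose $b\in k^\times$ with $cb^{p^h}=b$. Then $m_0\otimes b$ is a nonzero element of $\WW[\fJ]$.

Consider the set of tuples $(a_1,\dots,a_{f+1})$ for which $\chi_{a_1}\boxtimes\dots\boxtimes\chi_{a_{f+1}}$ is a subquotient of $\WW[\fJ]$. It is nonempty and stable under permutations. By the displayed isomorphism, it is also stable under changing the last entry. It therefore contains every tuple, and the lemma follows.
\end{proof}

We use two results of Pa\v sk\=unas~\cite[Theorem~1.1]{Pas07}. Let $\sigma$ be an irreducible smooth representation of $G$ with a central character. If $\sigma$ is a principal series, then $\sigma|_P$ has length two, and one constituent is a character. Otherwise $\sigma|_P$ is irreducible. If $\sigma$ is supersingular, then every $P$-homomorphism from $\sigma$ to a smooth $G$-representation with the same central character is $G$-equivariant.

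For a $P$-representation $X$ of finite length, let $l(X)$ be the number of its infinite-dimensional constituents. If $\pi$ has finite length, then so does $\pi|_P$, and $l(\pi)$ is at most the length of $\pi$. In that case, for finite subspaces of $\WW_\pi$,
\begin{equation}\label{eq:count}
V'\subsetneq V\quad\Longrightarrow\quad l(\Pi(V'))<l(\Pi(V)).
\end{equation}
Indeed, $\Pi(V)/\Pi(V')$ is nonzero by Proposition~\ref{prop:strict}. It has an irreducible quotient, on which $Y_0$ acts surjectively. This quotient is infinite-dimensional, since $Y_0$ acts locally nilpotently.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\pi$ has finite length. By Lemma~\ref{lem:characters}, some finite subspace $V\subset\WW_\pi$ involves all the characters $\chi_{a_1}\boxtimes\dots\boxtimes\chi_{a_f}$. As $\chi_1\neq\chi_2$, these characters form $f+1$ orbits under $S_f$. By Clifford theory, an irreducible representation of $\fG_f$ involves at most one orbit. So $V$ has length at least $f+1$. Applying~\eqref{eq:count} to a composition series gives $l(\pi)\geq f+1$.
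\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We quote the first theorem of~\cite[\S1.1]{BHHMS4}. Under our hypotheses, $\pi$ has a three-step filtration whose graded pieces are an irreducible principal series, a representation $\pi'$, and a second irreducible principal series. The representation $\pi'$ has length between $1$ and $f-1$, and its constituents are supersingular and pairwise nonisomorphic. If $\rhobar$ is split, then $\pi$ is the direct sum of the three pieces. If $\rhobar$ is nonsplit, then $\pi'$ is uniserial.

Genericity gives $\chi_1\neq\chi_2$, so Theorem~\ref{thm:lower} applies. Hence $\pi$ has length $f+1$ and $\pi'$ has length $f-1$. This proves (2).

Suppose that $\rhobar$ is split. By Lemma~\ref{lem:characters}, for $0\leq i\leq f$ there is a nonzero finite subspace $V_i\subset\WW_\pi$ involving only characters with exactly $i$ factors $\chi_1$. The sum of the $V_i$ is direct. Add the $V_i$ one at a time, in any order. By~\eqref{eq:count}, each step increases $l(\Pi(\,\cdot\,))$ by at least one, while $l(\pi)=f+1$. Therefore
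\[
l(\Pi(V_i))=1\quad\text{for every }i,\qquad l\Bigl(\sum_i\Pi(V_i)\Bigr)=l(\pi).
\]
Project to the direct summand $\pi'$, all of whose $P$-constituents are infinite-dimensional. The image of each $\Pi(V_i)$ is irreducible or zero, and these images span $\pi'$. Thus $\pi'|_P$ is semisimple. Each irreducible summand is isomorphic to $\sigma|_P$ for a supersingular constituent $\sigma$ of $\pi'$. Since $\pi$ has a central character, Pa\v sk\=unas's theorem shows that the embedding $\sigma\to\pi'$ is $G$-equivariant. Hence $\pi'$ is a semisimple representation of $G$, which proves (1).
\end{proof}

\begin{remark}
The argument needs the Shimura curve, through~\eqref{eq:igusa}, and does not treat definite quaternion algebras. The hypothesis that $F$ is unramified enters through the coordinates $Y_j$ in Section~\ref{sec:realization}. We have not compared the constituents obtained for a nonsplit $\rhobar$ with those obtained for its semisimplification.
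\end{remark}

\end{document}
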